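# Berry's random wave conjecture for random negatively curved metrics in high dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We multiply a Riemannian metric by a Gaussian conformal factor of finite but arbitrarily high smoothness, in sufficiently high dimension. Almost surely, if the new metric has ergodic geodesic flow, a density-one subsequence of its Laplace eigenfunctions converges locally to Berry's random wave. Moreover, all eigenfunctions have sup norm $O(\lambda^\varepsilon)$, and Weyl's law holds in windows containing $\lambda^\varepsilon$ eigenvalues. In particular, there are closed negatively curved manifolds that satisfy Berry's conjecture.

## 1. Introduction

Berry's random wave $\mathfrak B$ is the centred Gaussian field on $\mathbb R^d$ with covariance $\int_{S^{d-1}}e^{i(y-y')\cdot\xi}d\xi$, where $d\xi$ is the uniform probability measure. Berry [Be] conjectured that eigenfunctions of a chaotic system look like $\mathfrak B$ at the scale of the wavelength. Ingremeau [I] and Abert–Bergeron–Le Masson [ABL] made this precise, and García-Ruiz [GR] showed that their formulations agree. We use the density-one form of the conjecture, as in [EGP].

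### Previous results

Enciso, García-Ruiz and Peralta-Salas [EGP] point out that no chaotic system is known to satisfy the conjecture. They study a weaker consequence, *inverse localization*: rescaled eigenfunctions approximate every solution of $\Delta f+f=0$. They prove or disprove it for large classes of integrable billiards, and describe the chaotic case as beyond current reach. To my knowledge, the strongest related results are the following.

* Convergence to $\mathfrak B$ is known for special sequences on the flat torus and the square [Bo, BW, I, EGP]. An analogue holds for random regular graphs [BS].
* In negative curvature, Ingremeau and Vogel obtain Gaussian limits for randomly propagated Lagrangian states [IV1]. They also obtain a power saving in the sup norm for certain energy-dependent pseudodifferential perturbations of the Laplacian [IV2].
* For a fixed negatively curved metric, the general sup-norm bound is $\lambda^{(d-1)/2}/\sqrt{\log\lambda}$ [Bé]. Power savings are known for Hecke eigenfunctions in arithmetic cases, beginning with [IS].
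* For typical metrics the Weyl remainder has a logarithmic improvement [CG]. Random perturbations of Anosov systems have been analysed in frequency windows of width about $1/\log\lambda$ [Mo].

### Results

Let $(M,g_0)$ be a closed connected smooth manifold of dimension $d$. Let $(e_j)$ be a real orthonormal basis with $(1-\Delta_{g_0})e_j=\omega_j^2e_j$. Fix $\varsigma>0$ and an integer $k$. For independent standard Gaussians $\xi_j$, put
$$\varphi=\varsigma\sum_j\xi_j\,\omega_j^{-k-d/2}e_j,\qquad g=e^{2\varphi}g_0 .$$
Almost surely $g\in C^{k-1}$. The metric is sampled once and does not depend on the energy.

Let $-\Delta_gu_j=\lambda_j^2u_j$ be any real orthogonal eigenbasis, normalized so that $u_j^2$ has mean $1$. Fix a measurable $g_0$-orthonormal frame field. Rescaling it gives isometries $\iota_x:\mathbb R^d\to T_xM$ for every conformal metric. Set
$$u_{j,x}(y)=u_j\big(\exp^g_x(\iota_xy/\lambda_j)\big).$$

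**Theorem 1.** *Let $k\ge9$ and $d\ge64k^2$. Almost surely, if the geodesic flow of $g$ is ergodic, the following hold.*

1. *There is a set $\mathcal J\subset\mathbb N$ of density one with this property. If $x$ is uniform in $(M,g)$, then along $\mathcal J$ the pair $(x,u_{j,x})$ converges in law in $M\times C^2_{\rm loc}(\mathbb R^d)$ to $(x,\mathfrak B)$, with $\mathfrak B$ independent of $x$.*
2. *For every $\varepsilon>0$, the whole sequence satisfies $\|u_j\|_\infty=O(\lambda_j^\varepsilon)$.*
3. *For every $\varepsilon>0$, uniformly for $\lambda^{1-d+\varepsilon}\le\delta\le1$,*
$$\#\{j:\lambda\le\lambda_j\le\lambda+\delta\}\sim(2\pi)^{-d}|S^{d-1}|\operatorname{Vol}(g)\,\lambda^{d-1}\delta .$$

**Corollary 2.** *For these $k,d$, every smooth negatively curved metric on $M$ is a $C^{k-1}$ limit of negatively curved metrics satisfying 1–3. For these metrics, the following hold for all large $j\in\mathcal J$.*

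* *Given a solution of $\Delta f+f=0$ on $\mathbb R^d$, a ball $B$, a nonempty open set $U\subset M$ and $\varepsilon>0$, a fixed positive proportion of $x\in U$ satisfy $\|u_{j,x}-f\|_{C^2(B)}<\varepsilon$.*
* *The number of nodal domains of $u_j$ is comparable to $\lambda_j^d$.*

*Proof.* The field $\varphi$ lies in any given $C^{k-1}$ neighbourhood of $0$ with positive probability. Negative curvature is an open condition, and it implies ergodicity by Anosov's theorem. The first item follows because $\mathfrak B$ has full support among Helmholtz solutions [GR]. Apply it to the radial solution. Then a positive proportion of $M$ is covered by nodal domains of diameter $O(1/\lambda_j)$, which gives the lower bound in the second item. The upper bound is Courant's. ∎

Closed hyperbolic manifolds exist in every dimension, so Corollary 2 gives Anosov manifolds satisfying Berry's conjecture.

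The dimension is large ($d\ge5184$), and I have not optimized it. The proof uses the roughness of the random metric in an essential way. It does not cover $C^\infty$ metrics, constant curvature or planar billiards.

### Method

Section 3 proves a local Weyl law in polynomially small windows. Its starting point is that a wave cannot spend negative time in a region, so the random phase it acquires there cannot be undone. Section 4 shows that a local law and ergodicity make the kernel $|G(x,y)|^2$ of the resolvent mixing. Section 5 uses this to carry the local law almost to the level spacing. At that scale the remaining noise acts like a GOE matrix (Sections 6 and 7), and all quasimodes of the resulting matrix model are random waves (Section 8).

Several ideas come from elsewhere:

* complex translation of random parameters [CFS], and the use of Galilean invariance in dispersive estimates [JSS];
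* velocity averaging [GLPS], and the time averaging used in the quantum ergodicity theorem;
* the flow along characteristics from random matrix theory [SW];
* control of resolvent fluctuations by $L^4$ norms [BDH];
* Milman's proof of Dvoretzky's theorem.

We use standard semiclassical calculus [Z] and concentration inequalities [V].

## 2. Setup

Let $\lambda\to\infty$. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(\lambda^{-\infty})$. We write $X\prec Y$ if $|X|\le\lambda^\varepsilon Y$ w.o.p. for every $\varepsilon>0$. The symbol $\vartheta$ denotes $\lambda^{-c}$, where $c=c(k,d)>0$ may decrease finitely many times.

The quantities we estimate are w.o.p. Hölder in position, time and spectral parameter, with polynomially bounded constants. A polynomial net therefore makes w.o.p. bounds simultaneous in these parameters. We use this without further comment.

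### Splitting the field

Put
$$\beta=\frac1{2k+4},\qquad \nu=\lambda^\beta,\qquad\Lambda=\lambda^{2/3}.$$
Let $C_\rho$ be the covariance with eigenvalues $\varsigma^2\max(\omega_j,\rho)^{-2k-d}$. Its Cameron–Martin norm is comparable to
$$\rho^{k+d/2}\|f\|_{L^2(g_0)}+\|f\|_{H^{k+d/2}(g_0)}. \tag{2.1}$$
By the local Weyl bound and Gaussian concentration, a centred Gaussian field with covariance at most $C_\rho$ satisfies $\|f\|_{C^m(g_0)}\prec\rho^{m-k}$ for $m\le5$.

Write $\varphi$ as a sum of independent fields with covariances $C_1-C_\nu$, $C_\nu-C_\Lambda$ and $C_\Lambda$. Call the first two $\varphi_0$ and $\varphi_1$. Their frequencies are at most $\nu$ and $\Lambda$ respectively.

The conformal factors with ergodic flow form a Borel subset of $C^5(M)$. By inner regularity it suffices to prove the theorem on $\{\varphi\in\mathcal K\}$, where $\mathcal K$ is a compact set of such factors. On this event $\operatorname{dist}_{C^5}(\varphi_0,\mathcal K)\le1/\nu$, except with probability $O(\lambda^{-\infty})$. **We condition on such a $\varphi_0$.** All estimates are uniform in it.

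From now on, distances, integrals and norms refer to
$$\mathfrak g=\lambda^2e^{2\varphi_0}g_0,\qquad P=-\Delta_{\mathfrak g},\qquad N=\operatorname{Vol}(\mathfrak g)\asymp\lambda^d,$$
unless $g_0$ is indicated. The pairing $(u,v)=\int uv$ is bilinear. The *Schur norm* of a kernel is the larger of its $L^1\to L^1$ and $L^\infty\to L^\infty$ norms.

By Bernstein's inequality, $\nu^2e^{2\varphi_0}g_0$ has uniformly bounded geometry. The functional calculus with semiclassical parameter $\nu/\lambda$ gives two facts.

**(F1)** For $f\in C_c^\infty$, the kernel of $f(P)$ and its derivatives decay rapidly in $d(x,y)$. The kernel differs from the Euclidean radial kernel by $\vartheta$ times a rapidly decaying one. If $f$ is a symbol of order $-1$, then $f(P)$ has bounded Schur norm, and it differs from the Euclidean kernel by $O(\vartheta)$ in that norm. Constants depend on finitely many seminorms of $f$.

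**(F2)** Fix $b\in C_c^\infty(\mathbb R;[0,1])$ equal to $1$ on $[0,100]$. If $u,v$ have polynomially bounded norms and $P$-spectrum in $[0,10]$, then $b(P)(uv)=uv+O(\lambda^{-\infty})$.

Let $a=(d-2)/2$, and let $W_t$ be a cylindrical Brownian motion on real $L^2$. Define the finite-dimensional process
$$B_t=-(2+aP)^{-1}b(P)W_t,\qquad 0\le t\le t_*=c_*\lambda^{-2k}.$$
The operator $(2+aP)^{-1}b(P)$ has norm $O(\lambda^k)$ from $L^2(\mathfrak g)$ to the space (2.1) with $\rho=\Lambda$. Hence $\operatorname{Cov}B_{t_*}\le C_\Lambda$ when $c_*$ is small. We may therefore write
$$\varphi=\varphi_0+\varphi_1+\varphi_2+B_{t_*},$$
where, given $\varphi_0$, the last three terms are independent centred Gaussians and $\operatorname{Cov}\varphi_2\le C_\Lambda$. W.o.p.
$$\|\varphi_1\|_{C^4(g_0)},\quad\|\varphi_2\|_{C^4(g_0)},\quad\sup_t\|B_t\|_{C^4(g_0)}\ \le\ \nu^{-4}. \tag{2.2}$$

### The operator and its resolvent

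Put
$$V(f)=a\Delta f+a^2\nabla f\cdot\nabla f+1-e^{2f},\qquad H_t=P-1+V(\varphi_1+\varphi_2+B_t).$$
Under (2.2), the potential $V$ of $H_t$ satisfies $\|V\|_\infty\lesssim\vartheta$ and $\|\nabla V\|_\infty\lesssim\vartheta/\lambda$. If $v_j$ is $e^{a(\varphi-\varphi_0)}u_j$, normalized in $L^2$, then
$$H_{t_*}v_j=E_j\,e^{2(\varphi-\varphi_0)}v_j,\qquad E_j=\lambda_j^2/\lambda^2-1. \tag{2.3}$$

Fix $\chi\in C_c^\infty((-1,3);[0,1])$ equal to $1$ on $[0,2]$. Write $\chi=\chi(P)$, $\tilde\chi=\chi(P/3)$ and $\chi_x=\chi(x,\cdot)$. For $|z|\lesssim t_*$ and $\eta=\operatorname{Im}z>0$, put
$$G=(H_t-z)^{-1},\qquad\Gamma=\chi G\chi,\qquad\Gamma_x=\Gamma(x,\cdot).$$
The kernels of $G$ and $\Gamma$ are symmetric. The Euclidean counterpart of $\Gamma$ is
$$\Gamma^0(|y|)=(2\pi)^{-d}\int\frac{\chi(|\xi|^2)^2e^{iy\cdot\xi}}{|\xi|^2-1-i0}\,d\xi=O\big(\langle y\rangle^{-(d-1)/2}\big).$$
Its imaginary part is $\kappa$ times the covariance of $\mathfrak B$, where $\kappa=\frac\pi2(2\pi)^{-d}|S^{d-1}|$. A *local law* is a bound on
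$$\Psi=\sup_{x,y}|\Gamma(x,y)-\Gamma^0(d(x,y))|.$$

High frequencies are controlled by $\Gamma$. Let $\mathsf E=(1-\chi)(P-1-z)^{-1}$ and $J=(1+\mathsf EV)^{-1}$. In Schur norm, $\mathsf E=O(1)$ and $J=1+O(\vartheta)$. From $(1-\chi)G=\mathsf E(1-VG)$ and its transpose,
$$G\chi=J\Gamma+J\mathsf E\chi,\qquad G=J\Gamma J^T+J\chi \mathsf EJ^T+J\mathsf E. \tag{2.4}$$
We always have the Ward identity $\|G\chi_x\|^2=\operatorname{Im}\Gamma(x,x)/\eta$. When $\Psi\le1$, it follows that
$$\|G\chi_x\|\lesssim\eta^{-1/2},\qquad\|(1-\chi)G\chi_x\|\lesssim\vartheta\eta^{-1/2},\qquad\|(1-\chi)G\|\lesssim\vartheta/\eta. \tag{2.5}$$
For multiplication by $X\in L^2$ we then have
$$\|X\chi G\|_{HS}\lesssim\eta^{-1/2}\|X\|_2,\qquad\|\Gamma X\Gamma\|_{HS}\lesssim\eta^{-3/2}\|X\|_2. \tag{2.6}$$

## 3. A local law at a polynomial scale

**Proposition 3.** *At time $t=0$, if $|z|\asymp\eta\asymp t_*$, then $\Psi\le\vartheta$ w.o.p.*

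Write $H_0=H^\flat+V_1+V_2$. Here $H^\flat=P-1+V(\varphi_1)$, and
$$V_1=a\Delta\varphi_2+2a^2\nabla\varphi_1\cdot\nabla\varphi_2-2e^{2\varphi_1}\varphi_2$$
is the part linear in $\varphi_2$. Thus $\|V_1\|_\infty\prec\Lambda^{-k}$ and $\|V_2\|_\infty\prec\Lambda^{-2k}$.

Let $U(\tau)=e^{-i\tau H^\flat}$ and $\tau_0=\lambda/\nu$. For fixed $x$, define
$$\psi_0(\tau)=U(\tau)\chi_x,\qquad\psi_1(\tau)=-i\int_0^\tau U(\tau-s)\tilde\chi V_1\psi_0(s)\,ds,\qquad\psi=\psi_0+\psi_1 .$$

**Lemma 4.** *Fix $c_1>0$. For $\lambda^{c_1}\le\tau\le\tau_0$, all $y$, and $j=0,1$,*
$$\|\psi_j(\tau)\|_{L^2(B(y,\tau^{1-\beta}))}\prec\tau^{-\beta d/2}.$$
*Moreover, w.o.p., for all $s\le\tau$ the function $\psi_j(s)$ is $O(\lambda^{-\infty})$ in $L^2$ outside $B(x,C\tau)$.*

*Proof.* Divide lengths and times by $\tau$. Put $\hbar=1/\tau$ and $\rho=\hbar^\beta\ge1/\nu$. The rescaled metric has bounded geometry. In a dilated chart of $M$ around $x$ it is within $o(1)$ of the Euclidean metric in $C^2$. By (2.2) and Bernstein's inequality,
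$$|\partial^\alpha V(\varphi_1)|\lesssim\nu^{-4}\hbar^{-2(|\alpha|-1)/3}\qquad(|\alpha|\ge1).$$

We use the symbol class $S_\beta$. Call a function *localized* at a point of $T^*M$ if, up to $O(\lambda^{-\infty})$, it is microlocalized within $O(\rho)$ of that point. Since $\beta+2/3<1$, multiplication by a function with derivatives $O(\hbar^{-2|\alpha|/3})$ preserves localization.

The propagator $U$ transports localization along the geodesic flow. To see this, let $w(s)$ be a solution with localized initial data. Choose nested cutoffs $A_j=1-\operatorname{Op}(b_j)$, with $b_j\in S_\beta$, that annihilate the data and such that $A_{j+1}=1$ on the microsupport of $A_j$. Conjugate them by the propagator of $P$. Egorov's theorem and the commutator expansion give
$$\frac d{ds}\|A_j(s)w\|\le\hbar^{-1}\|[V(\varphi_1),A_j(s)]w\|\lesssim\nu^{-4}\rho^{-1}\|A_{j+1}(s)w\|+O(\lambda^{-\infty}).$$
Each step gains $\nu^{-3}$, so iteration proves the claim.

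Decompose $\chi_x$ into pieces localized at $(x,\theta)$, where $\theta$ ranges over a bounded part of $\rho\mathbb Z^d$. Each piece has norm $O(\rho^{d/2})$, because $\|\chi_x\|_1\lesssim1$ in the original units.

Suppose that at rescaled time $s\in[0,1]$ we multiply by $q(X)e^{i\zeta\cdot X/\hbar}$ and apply $\tilde\chi$. Here $X$ is the coordinate, and $q$ has the derivative bounds above. The result is negligible unless $|\zeta|\lesssim1$. In that case, at time $1$ the piece $\theta$ is localized over
$$x+2\theta+2(1-s)\zeta+o(1),$$
where the error is small in $C^1$ as a function of $\theta$. So only $O(1)$ pieces meet a given ball of radius $\rho$. The norm in that ball is therefore $O(\rho^{d/2})$, uniformly in $s$ and $\zeta$. The same argument without the multiplication proves the lemma for $\psi_0$.

For $\psi_1$, condition on $\varphi_1$. By (2.1), in an undilated chart the covariance of $\varphi_2$ is dominated by that of a stationary field with spectral density $C(\Lambda+|\xi|)^{-2k-d}$. Apply the preceding bound to each plane wave of that field:
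$$\mathbb E\|\psi_1(\tau)\|^2_{L^2(B(y,\tau^{1-\beta}))}\lesssim\tau^2\rho^d\int\frac{(1+|\xi|/\lambda)^4}{(\Lambda+|\xi|)^{2k+d}}\,d\xi\lesssim\rho^d.$$
Since $\psi_1$ is Gaussian, this gives the first bound. The bound outside $B(x,C\tau)$ follows in the same way. ∎

Put $\ell=\lambda/\nu^2$ and $\delta=\nu^{-d/4}$. The assumption $d\ge64k^2$ gives
$$\delta\le\lambda^{-6k-3}. \tag{3.1}$$
Covering by balls of radius $\tau^{1-\beta}$, we obtain
$$\|\psi_j(\tau)\|_{L^2(B(y,C\tau\nu^{-1/2}))}\prec\delta\qquad(\ell\nu^{1/2}\le\tau\le\tau_0). \tag{3.2}$$

**Lemma 5.** *For all $x,y$, the quantity $F=(G\chi_y,\psi(\tau_0))$ satisfies $F\prec\lambda^{-1/2}$.*

*Proof.* Take a maximal $\ell$-separated set $\{y_\alpha\}$, and let $1_\alpha$ be the indicators of its Voronoi cells. Then $F=\sum_\alpha F_\alpha$, where $F_\alpha=(G\chi_y,1_\alpha\psi(\tau_0))$.

Discard the cells with $d(y_\alpha,x)\le C'\ell\nu^{1/2}$ or $d(y_\alpha,y)\le5\ell$, where $C'$ is large. By (3.2), their total contribution is $\prec\delta/\eta$. For each remaining cell, Lemma 4 and (3.2) give
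$$\sup_{\tau\le\tau_0}\|\psi_j(\tau)\|_{L^2(B(y_\alpha,4\ell))}\prec\delta. \tag{3.3}$$

*A complex shift in one cell.* Choose a smooth $\varpi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,3]$ and supported in $[0,4]$, with $|\varpi'|+|\varpi''|\lesssim_\varepsilon\varpi^{1-\varepsilon}$ for every $\varepsilon>0$. Put
$$h_\alpha=\nu^{-2k}\varpi\big(d(\cdot,y_\alpha)/\ell\big).$$
Let $\tilde h_\alpha$ be its projection to the modes $\omega_j\le\Lambda/2$. Then $\tilde h_\alpha-h_\alpha=O(\lambda^{-\infty})$ with all derivatives. By (2.1), the Cameron–Martin norm $\mathsf n_\alpha$ of $\tilde h_\alpha$ for the law of $\varphi_1$ is $O(1)$.

Replace $\varphi_1$ by $\varphi_1+is\tilde h_\alpha$, where $0\le s\le1$. For $f=\varphi_1$ or $f=\varphi_1+\varphi_2$,
$$\operatorname{Im}V(f+ish_\alpha)=sa\Delta h_\alpha+2sa^2\nabla f\cdot\nabla h_\alpha-e^{2f}\sin(2sh_\alpha)\le-sh_\alpha+O(\lambda^{-\infty}).$$
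So the shift is dissipative: $\|G\|\le2/\eta$, and $\|U(\tau)\|\le2$ for $0\le\tau\le\tau_0$. Up to negligible errors, it changes the potentials only in $B(y_\alpha,4\ell)$. Duhamel's formula and (3.3) show that it changes $\psi$ by $\prec\lambda^2\delta$. Therefore
$$F_\alpha(\varphi_1+is\tilde h_\alpha)\prec\lambda^2\delta/\eta. \tag{3.4}$$

At $s=1$, put $f=G\chi_y$. Take nested cutoffs $\theta_j$ supported in $B(y_\alpha,3\ell)$, equal to $1$ on the cell, with $|\nabla\theta_j|\lesssim1/\ell$. Pair the equation for $f$ with $\theta_j^2\bar f$. The source $\chi_y$ is negligible on this ball.

The real part gives $\|\theta_j\nabla f\|\lesssim\|\theta_{j+1}f\|+O(\lambda^{-\infty})$. The imaginary part then gives
$$\nu^{-2k}\|\theta_jf\|^2\lesssim\ell^{-1}\|\theta_{j+1}f\|^2+O(\lambda^{-\infty}).$$
Since $\nu^{2k}/\ell=\nu^{-2}$, iteration yields
$$F_\alpha(\varphi_1+i\tilde h_\alpha)=O(\lambda^{-\infty}). \tag{3.5}$$

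*Integration by parts.* Let $\partial_\alpha$ be the derivative in $\varphi_1$ along $\tilde h_\alpha$. Let $Z_\alpha$ be the linear functional with $\mathbb E\,\partial_\alpha Y=\mathbb E\,Z_\alpha Y$. The holomorphic function
$$Y_\alpha(w)=F_\alpha(\varphi_1+w\tilde h_\alpha)\,e^{-wZ_\alpha-w^2\mathsf n_\alpha^2/2}$$
satisfies $Y_\alpha'=(\partial_\alpha-Z_\alpha)Y_\alpha$. Integrating from $0$ to $i$ gives, for a test function $\Xi$,
$$\mathbb E\,F_\alpha\Xi=\mathbb E\,Y_\alpha(i)\Xi+i\int_0^1\mathbb E\,Y_\alpha(is)\,\partial_\alpha\Xi\,ds. \tag{3.6}$$

Take $\Xi=\Theta F^{p-1}\bar F^p$. Here $\Theta$ is a Lipschitz cutoff equal to $1$ when $\varphi_1,\varphi_2$ satisfy (2.2), and supported where they satisfy twice those bounds. On its support all quantities are polynomially bounded. Hence events of probability $O(\lambda^{-\infty})$, and derivatives of $\Theta$, contribute $O(\lambda^{-\infty})$.

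The bumps have bounded overlap, so $\sum_\alpha|\partial_\alpha V|\lesssim1$ pointwise. The resolvent and Duhamel formulas therefore give $\sum_\alpha|\partial_\alpha F|\prec\eta^{-2}$. The number of cells does not enter this bound.

Sum (3.6) over the remaining cells, and use (3.4) and (3.5):
$$\mathbb E\,\Theta|F|^{2p}\lesssim\lambda^\varepsilon\delta\eta^{-1}\,\mathbb E\,\Theta|F|^{2p-1}+\lambda^{2+\varepsilon}\delta\eta^{-3}\,\mathbb E\,\Theta|F|^{2p-2}+O(\lambda^{-\infty}).$$
By (3.1), $\lambda^2\delta\eta^{-3}\lesssim\lambda^{-1}$. Hölder's and Markov's inequalities finish the proof. ∎

*Proof of Proposition 3.* We have $i\partial_\tau\psi=H_0\psi-r$, where
$$r=(V_1+V_2)\psi_1+V_2\psi_0+(1-\tilde\chi)V_1\psi_0.$$
Integration in $\tau$ gives
$$\Gamma(y,x)=i\int_0^{\tau_0}e^{iz\tau}(\chi_y,\psi(\tau))\,d\tau+e^{iz\tau_0}F-i\int_0^{\tau_0}e^{iz\tau}(G\chi_y,r)\,d\tau.$$

In the first integral, $\psi_1$ contributes $\prec\lambda^2\Lambda^{-k}$. By Lemma 4, $(\chi_y,\psi_0(\tau))\prec\tau^{-2}$ for $\tau\ge\lambda^{c_1}$, and its Euclidean analogue obeys the same bound. For $\tau\le\lambda^{c_1}$, with $c_1$ small, Duhamel's formula and (F1) replace it by that analogue. So the first term is $\Gamma^0(d(x,y))+O(\vartheta)$.

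The elliptic parametrix for $H^\flat$, with semiclassical parameter $\Lambda/\lambda$, gives
$$\|(1-\tilde\chi)G\chi_y\|\prec1+\Lambda^{-k}\|G\chi_y\|.$$
The Ward identity gives $\|G\chi_y\|\lesssim\lambda^k(1+\Psi)^{1/2}$. Since $k\ge9$, the last integral is
$$\prec\lambda^2\Lambda^{-2k}\|G\chi_y\|+\lambda\Lambda^{-k}\lesssim\lambda^{-1}(1+\Psi)^{1/2}.$$
Together with Lemma 5, this proves $\Psi\le\vartheta$. ∎

## 4. A local law implies mixing

Let $T$ and $S$ be the operators with kernels $|\Gamma(x,y)|^2$ and $\Gamma(x,y)^2$. Let $\Pi_0$ be the orthogonal projection onto constants. The next statement is deterministic. It is the only place where ergodicity is used.

**Proposition 6.** *Assume (2.2) and $\Psi=o(1)$. Then, in operator norm on $L^2$,*
$$\|T-(\kappa/\eta)\Pi_0\|+\|S-\Pi_0S\Pi_0\|=o(1/\eta).$$

By compactness it suffices to treat a sequence $\lambda\to\infty$ along which $\varphi_0\to\varphi_\infty\in\mathcal K$.

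We consider finite sums $A=\sum A_\alpha(x)D^\alpha$. Here $D=-i\partial$ in charts from a fixed finite atlas dilated by $\lambda$, and the coefficients are supported in fixed compact parts of the charts. Put $|A|=\sum\|A_\alpha\|_2$. Let $\|A\|_*$ be the $L^2$ norm of $\sum A_\alpha(x)\xi^\alpha$ on the unit cosphere bundle of $\mathfrak g$, with probability measure on the fibres.

**Lemma 7.** *Given $\delta>0$, for large $\lambda$ every mean-zero $X$ with $\|X\|_2=1$ can be written as $X=A+[P,Y]$, where*
$$\|A\|_*\lesssim\delta,\qquad|A|\le C_\delta,\qquad|Y|\le C_\delta\lambda.$$
*The atlas and the orders of $A$ and $Y$ do not depend on $\lambda$ or $X$.*

*Proof.* Write $X=X'+X''$, where $X'$ is the projection to the span of $e_1,\dots,e_K$.

*High frequencies.* The affine functions
$$h_\zeta(\xi)=\frac{2\zeta\cdot\xi+|\zeta|^2}{|\zeta|+|\zeta|^2},\qquad\zeta\ne0,$$
lie in a compact family of nonzero affine functions. Each vanishes only on a null subset of the sphere. We can therefore choose polynomials $p_\zeta$ measurably from a finite list so that $\|1-h_\zeta p_\zeta\|_{L^2(S^{d-1})}\le\delta$.

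Choose charts in which the limiting metric is $\epsilon$-close to Euclidean, and a subordinate partition $\sum\theta_l^2=1$. Let $Y''$ have symbol
$$\sum_l\theta_l(x)\,(2\pi)^{-d}\int_{|\zeta|>R/\lambda}e^{ix\cdot\zeta}\,\widehat{\theta_lX''}(\zeta)\,\frac{p_\zeta(\xi)}{|\zeta|+|\zeta|^2}\,d\zeta.$$
The coefficients of the $l$-th integral have norm at most $C_\delta(\lambda/R)\|\theta_lX''\|$. Their first and second derivatives have norm at most $C_\delta\|\theta_lX''\|$.

Commuting with the flat operator $-\Delta$ multiplies the integrand by $2\zeta\cdot\xi+|\zeta|^2$. Derivatives of $\theta_l$ and of the metric are $O(1/\lambda)$. Plancherel's theorem, and Cauchy–Schwarz in $l$, give
$$\|X''-[P,Y'']\|_*\lesssim\delta+C_\delta\epsilon+C_{\delta,\epsilon}/R+\sum_l\|1_{|D|\le R/\lambda}\,\theta_lX''\|+o(1).$$
The last sum tends to zero as $K\to\infty$, uniformly in $\lambda$ and $X$. Indeed, in undilated coordinates $1_{|D|\le R}\theta_l$ is a compact operator. Choose $\epsilon$, $R$ and $K$, in that order.

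*Low frequencies.* The functions $\sqrt N X'$ lie in a bounded subset of a fixed finite-dimensional space. Their means are $O(\delta)$ if $K$ is large. Let $\mathcal X$ generate the geodesic flow $\Phi_s$ of $e^{2\varphi_\infty}g_0$. For a function $f$ on the cosphere bundle, set
$$y=-\int_0^{s_0}(1-s/s_0)\,f\circ\Phi_s\,ds.$$
Then $f-\mathcal Xy$ is the average of $f\circ\Phi_s$ over $[0,s_0]$. By the mean ergodic theorem, for $f=\sqrt NX'$ this is $O(\delta)$ in $L^2$ once $s_0$ is large.

Approximate $y$ in $C^1$ by a polynomial in $\xi$ with smooth coefficients, doing so on a basis of the finite-dimensional space. Quantize it, and multiply by $i\lambda/(2\sqrt N)$. This gives $Y'$ with $\|X'-[P,Y']\|_*\lesssim\delta+o(1)$. Take $Y=Y'+Y''$. ∎

*Proof of Proposition 6.* Let $X,X_1$ be unit vectors in $L^2$, with $X$ of mean zero. Let $G^\#$ be $G$ or $G^*$, and define $\Gamma^\#$ and $z^\#$ accordingly. We claim that
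$$\operatorname{Tr}(X_1\Gamma X\Gamma^\#)=o(1/\eta). \tag{4.1}$$
Write $X=A+[P,Y]$ as in Lemma 7.

Since $\Gamma=\tilde\chi\Gamma\tilde\chi$, the local law also controls derivatives of $\Gamma$ on the diagonal. The Ward identity gives
$$\|A\Gamma^\#\|_{HS}^2\le\eta^{-1}\operatorname{Tr}(A\operatorname{Im}\Gamma\,A^*)=\eta^{-1}\big(\kappa\|A\|_*^2+o(1)|A|^2\big).$$
By (2.6), the contribution of $A$ to (4.1) is $O(\delta/\eta)$. Likewise $\|Y\Gamma^\#\|_{HS}\lesssim_\delta\lambda\eta^{-1/2}$.

Put $\tilde Y=\chi Y\chi$, so that $\chi[P,Y]\chi=[H_t,\tilde Y]-[V,\tilde Y]$. We have
$$G[H_t,\tilde Y]G^\#=\tilde YG^\#-G\tilde Y+(z-z^\#)G\tilde YG^\#.$$
This contributes $O_\delta(\lambda\eta^{-1/2})=o(1/\eta)$.

For the remaining term, write
$$[V,\tilde Y]=[V,\chi]Y\chi+\sum\chi Y_\alpha[V,D^\alpha\chi].$$
Both commutators on the right have kernels bounded by $\vartheta/\lambda$ times a rapidly decaying kernel. Also, by (2.4), $\|\chi G^\#f\|_2\lesssim\eta^{-1/2}(\|f\|_1+\|f\|_2)$. Hilbert–Schmidt Cauchy–Schwarz therefore bounds this contribution by $O_\delta(\vartheta/\eta)$. Since $\delta$ is arbitrary, (4.1) follows.

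Thus $T(1-\Pi_0)$ and $S(1-\Pi_0)$ have norm $o(1/\eta)$. The kernels of $T$ and $S$ are symmetric. Finally, the Ward identity and (2.5) give $T1=(\kappa+o(1))/\eta$ uniformly. ∎

## 5. The local law almost down to the level spacing

Put $Q=\lambda+\sup_x\|\Gamma_x\|_4^4$.

**Lemma 8.** *There is a constant $m$ with $\operatorname{Im}m=\kappa$ and the following property. Evaluate $\Gamma$ along a curve with $dz_t=-m\,dt$. As long as (2.2) holds and $\Psi\le1$,*
$$d\Gamma=-\Gamma\,dW\,\Gamma+d\mathcal E+(\Gamma X\Gamma+R)\,dt,\qquad X(x)=\Gamma(x,x)-\Gamma^0(0). \tag{5.1}$$
*Here $dW$ acts by multiplication, and*
$$|R(x,y)|\lesssim\vartheta/\eta,\qquad\|R(x,\cdot)\|_2\lesssim\vartheta\eta^{-3/2}. \tag{5.2}$$
*The kernel $\mathcal E(x,y)$ is a martingale whose quadratic variation rate $r(x,y)$ satisfies*
$$r(x,y)\lesssim\vartheta Q,\qquad\int r(x,y)\,dy\lesssim\vartheta\eta^{-2}. \tag{5.3}$$

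*Proof.* We chose $B_t$ so that $(a\Delta-2)\,dB=b(P)\,dW$. Itô's formula and (F1) give
$$dH=(b(P)+K')\,dW+(m_1+O(\vartheta))\,dt.$$
Here $m_1$ is a real constant, and the kernel of $K'$ is $\vartheta$ times a rapidly decaying kernel.

Let $\mathcal C=(b(P)+K')(b(P)+K')^T$, and let $\circ$ denote the pointwise product of kernels. The drift of $\Gamma$ is
$$\chi G\big(\mathcal C\circ G-m-m_1+O(\vartheta)\big)G\chi.$$

Put $e(s)=(1-\chi(s)^2)/(s-1)$. By (2.4), $G-\Gamma-e(P)$ is the sum of a kernel that is uniformly $O(\vartheta)$ and a kernel of Schur norm $O(\vartheta)$. Hence, in operator norm,
$$\mathcal C\circ G=b^2(P)\circ\Gamma+b^2(P)\circ e(P)+O(\vartheta)=O(1).$$
By (2.5), we may replace the outer factors $\chi G$ and $G\chi$ by $\Gamma$, and discard the $O(\vartheta)$ terms. The errors satisfy (5.2).

By (F2), $b^2(P)\circ\Gamma$ acts between the two outer factors as multiplication by $\Gamma(x,x)$. By (F1), $b^2(P)\circ e(P)=\tilde e(P)+O(\vartheta)$ for a real smooth symbol $\tilde e$, obtained by Euclidean convolution. Since
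$$(P-1)\Gamma=\chi^2+\chi(z-V)G\chi,$$
we may replace $\tilde e(P)$ by $\tilde e(1)$, again with an error satisfying (5.2). This proves the drift formula with $m=\Gamma^0(0)+\tilde e(1)-m_1$.

Put $f_x=G\chi_x$. The martingale part of $d\Gamma(x,y)$ is $-(f_xf_y,(b(P)+K')dW)$. By (F2),
$$r(x,y)\lesssim\|f_xf_y-\Gamma_x\Gamma_y\|_2^2+\vartheta\|\Gamma_x\Gamma_y\|_2^2+O(\lambda^{-\infty}).$$
By (2.4), $\|f_x-\Gamma_x\|_4\lesssim\vartheta Q^{1/4}$. Also, every row and column of $G\chi-\Gamma$ has $L^2$ norm $O(\vartheta\eta^{-1/2})$. These two bounds give (5.3). ∎

The total drift $\mathsf D=\Gamma X\Gamma+R$ satisfies (5.2) with $\vartheta+\Psi$ in place of $\vartheta$. By interpolation,
$$\|\mathsf D(x,\cdot)\|_4\lesssim(\vartheta+\Psi)\eta^{-5/4}. \tag{5.4}$$

Fix $\gamma>0$, as small as we wish, and small compared with the exponent in $\vartheta$. Let
$$\mathcal D=\{z:|\operatorname{Re}z|\le t_*,\ \lambda^{\gamma-d}\le\operatorname{Im}z\le t_*\}.$$

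**Proposition 9.** *Fix $t'\in[t_*/2,t_*]$ and put $z_t=z+(t'-t)m$. W.o.p., for all $z\in\mathcal D$ and $t\le t'$,*
$$\Psi\le\lambda^{-0.4\gamma},\qquad\|T-(\kappa/\eta)\Pi_0\|+\|S\|=o(1/\eta). \tag{5.5}$$
*Moreover,*
$$Q\prec\mathcal F_t:=\eta^{-1}\big(\lambda^{-1.6\gamma}+(N\eta)^{-1}\big),\qquad\eta=\operatorname{Im}z_t. \tag{5.6}$$

*Proof.* Stop the process when (2.2) fails, or when for some $z\in\mathcal D$ we have $\Psi\ge\lambda^{-0.4\gamma}$ or $\eta Q\ge\lambda^{-0.9\gamma}$. We will improve both bounds up to the stopping time. Note that $d\eta=-\kappa\,dt$ and $\int dt/\eta\lesssim\log\lambda$.

At $t=0$, Proposition 3 gives $\Psi\le\vartheta$. The inequality $|\Gamma|^4\lesssim|\Gamma^0|^4+\Psi^2|\Gamma|^2$ then gives $Q\lesssim\vartheta/\eta\lesssim\mathcal F_0$.

*Step 1: the norm of $S$.* By Proposition 6, only the constant mode remains. By (2.5),
$$N^{-1}(1,S1)=N^{-1}\operatorname{Tr}(\chi G^2\chi)+O(\vartheta/\eta).$$
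Compare $z_t$ with another curve of the family at horizontal distance $\lambda^{-0.2\gamma}\eta$. Both satisfy the local law. The second-order resolvent expansion has remainder $O(\lambda^{-0.4\gamma})$ on the diagonal. Hence $|\chi G^2\chi(x,x)|\lesssim\lambda^{-0.2\gamma}/\eta$.

Thus $\|S\|_{2\to2}=o(1/\eta)$. Since $\|S\|_{\infty\to\infty}\lesssim1/\eta$, interpolation gives $\|S\|_{p\to p}=o(1/\eta)$ for each fixed $p\in[2,\infty)$.

*Step 2: the bound on $\Psi$.* The martingale part of each entry of $\Gamma$ has quadratic variation $\lesssim\int Q\,dt\lesssim\lambda^{-0.9\gamma}\log\lambda$. It is therefore $\prec\lambda^{-0.45\gamma}$.

On the diagonal, $\Gamma X\Gamma$ equals $SX$. So (5.1) and Step 1 give
$$N^{-1/p}\|X_t\|_p\le\lambda^{-0.44\gamma}+o(1)\int_0^tN^{-1/p}\|X_s\|_p\,\frac{ds}{\eta_s}.$$
Gronwall's inequality loses only a factor $\lambda^{o(1)}$. Hence $\|X_t\|_p\le N^{1/p}\lambda^{-0.43\gamma}$.

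Since $|\Gamma|\lesssim1$, Hölder's inequality gives $|\Gamma X\Gamma(x,y)|\lesssim\|X\|_p/\eta$. Choose $p$ large and integrate (5.1). This yields $\Psi\le\lambda^{-0.42\gamma}$.

*Step 3: the bound on $Q$.* Put $Q_x=\|\Gamma_x\|_4^4$ and $T_x=|\Gamma_x|^2$. The quadratic variation rate $v(x,y)$ of $\Gamma(x,y)$ is at most $2(T^2)(x,y)+2r(x,y)$, where $T^2$ is the operator square. By Proposition 6 and (5.3),
$$I_x:=\int T_x(y)v(x,y)\,dy\lesssim(T_x,TT_x)+\frac{\vartheta}{\eta^2}\lesssim o(1)\frac{Q_x}\eta+\frac1{N\eta^3}+\frac\vartheta{\eta^2}.$$
The Itô correction for $Q_x$ is at most $6I_x$. By Cauchy–Schwarz, the quadratic variation rate of $Q_x$ is at most $16Q_xI_x$. By (5.4), its remaining drift is at most
$$CQ_x^{3/4}\lambda^{-0.4\gamma}\eta^{-5/4}\le\varepsilon Q_x/\eta+C_\varepsilon\lambda^{-1.6\gamma}\eta^{-2}.$$

Consequently, for fixed $p$ and $\varepsilon$ and large $\lambda$, the stopped process satisfies
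$$\frac d{dt}\mathbb EQ_x^p\le\eta^{-1}\big(\varepsilon\,\mathbb EQ_x^p+C_{p,\varepsilon}\mathcal F_t^p\big).$$
Since $\mathcal F_t$ increases, Gronwall's and Markov's inequalities give (5.6). In particular $\eta Q\prec\lambda^{-\gamma}$.

Both stopping bounds have been improved, so w.o.p. the process does not stop before $t'$. ∎

From now on, put
$$\sigma=\lambda^{1.2\gamma-d},\qquad n=N\sigma\asymp\lambda^{1.2\gamma}.$$
Apply (5.5) at its terminal time $t'$, together with the continuity theorem for Stieltjes transforms. For a real deterministic $E=O(\sigma)$ and a fixed bounded interval $I$, the projection $\Pi_I=1_{\sigma I}(H_{t'}-E)$ satisfies w.o.p.
$$(\chi_x,\Pi_I\chi_y)=\frac{\sigma|I|}\pi\big(\operatorname{Im}\Gamma^0(d(x,y))+o(1)\big),\qquad\operatorname{rank}\Pi_I=\Big(\frac\kappa\pi|I|+o(1)\Big)n, \tag{5.7}$$
uniformly in $x,y$. For the rank we used $\|(1-\chi)\Pi_I\|\lesssim\vartheta$.

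## 6. A Gaussian fourth moment

Fix a small $\epsilon>0$. Follow the curve $z_t$ that ends at $z_{t_*}=i\epsilon\sigma$. Let $t_1$ be the time at which $\eta=\sigma$.

**Proposition 10.** *At time $t_1$, w.o.p.,*
$$\iint(\operatorname{Im}\Gamma(x,y))^2=(\tfrac12\kappa+o(1))\frac N\sigma,\qquad\iint(\operatorname{Im}\Gamma(x,y))^4=(\tfrac34\kappa^2+o(1))\frac1{\sigma^2}.$$

*Proof.* Let $K$ be either of the kernels $\operatorname{Re}\Gamma$ and $\operatorname{Im}\Gamma$. In this proof, powers of $K$ are pointwise. By (5.5), at every time,
$$N^{-1}\iint K^2=\tfrac12N^{-1}(1,(T\pm\operatorname{Re}S)1)=\frac{\kappa+o(1)}{2\eta}. \tag{6.1}$$
This proves the first statement.

Put $Z_K=\iint K^4$, and let $Z$ be the sum of the two $Z_K$. Then $Z\asymp\|T\|_{HS}^2=\|S\|_{HS}^2$. Start at the time when $\eta=\lambda^{1.5\gamma-d}$. From then on, (5.6) gives $Q\prec(N\eta^2)^{-1}$ and $Z\prec\eta^{-2}$. In particular, the starting value of $Z$ is at most $\lambda^{-0.5\gamma}\sigma^{-2}$.

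The main noise in (5.1) gives $K$ the quadratic variation rate $\frac12(T^2\pm\operatorname{Re}S^2)$, with operator squares. By (5.5),
$$\|T^2-(\kappa/\eta)^2\Pi_0\|_{HS}+\|S^2\|_{HS}=o(1/\eta)\big(Z^{1/2}+1/\eta\big).$$
With (6.1), the resulting Itô correction for $Z_K$ is
$$\tfrac32\kappa^3\eta^{-3}+o(1)(Z+\eta^{-2})/\eta.$$

The terms involving $\mathcal E$ change this by $\prec\vartheta\eta^{-3}$. By (5.4), the drift $\mathsf D$ contributes
$$\lesssim NQ^{3/4}\lambda^{-0.4\gamma}\eta^{-5/4}\prec(N\eta)^{1/4}\lambda^{-0.4\gamma}\eta^{-3}.$$
This is $o(\eta^{-3})$, because $1.5/4<0.4$.

It remains to bound the martingale part of $Z_K$. By (2.6), its main part has quadratic variation rate
$$\lesssim\eta^{-3}\iint|\Gamma|^6\lesssim\eta^{-3}(N+\Psi^2Z)\prec\lambda^{-0.8\gamma}\eta^{-5}.$$
The part from $\mathcal E$ has rate $\lesssim Z\iint K^2r\prec\vartheta\eta^{-5}$. So the martingale is $o(\eta^{-2})$ w.o.p.

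Gronwall's inequality gives $Z\lesssim\eta^{-2}+\lambda^{-0.4\gamma}\sigma^{-2}$. Integrating once more, with $dt=-d\eta/\kappa$, gives $Z_K(t_1)=(\frac34\kappa^2+o(1))\sigma^{-2}$. ∎

## 7. The remaining noise is a GOE matrix

Condition on the past at time $t_1$, assuming (5.7) and Proposition 10. Fix a large constant $L$, to be chosen after $\epsilon$. Put
$$D=H_{t_1}-\operatorname{Re}z_{t_1},\qquad\Pi=1_{[-L\sigma,L\sigma]}(D),\qquad\mathcal H=\operatorname{Ran}\Pi,\qquad p_x=\Pi\chi_x.$$
We regard $\mathcal H$ as a real space. Its dimension is comparable to $Ln$. The $o(1)$ terms below may depend on $\epsilon$ and $L$.

**Lemma 11.** *On $[t_1,t_*]$ there is a Brownian motion $\mathcal G_t$ in $\operatorname{Sym}(\mathcal H)$, linear in $W_t-W_{t_1}$ and with covariance $(2/N)\,\mathrm{Id}$ per unit time, such that*
$$\mathbb E\|\Pi\chi\,dW\,\chi\Pi-d\mathcal G\|_{HS}^2=o(n^2/N)\,dt.$$

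*Proof.* Put
$$\mathsf R=\sigma(D^2+\sigma^2)^{-1/2},\qquad w_x=\mathsf R\chi_x,\qquad\rho=\int w_x\otimes w_x\,dx\le1.$$
Then $(w_x,w_y)=\sigma\operatorname{Im}\Gamma(x,y)$.

Compare the tensor $\mathcal A=\int w_x^{\otimes4}dx$ with the Wick tensor $\mathcal A^0$. The latter is $N^{-1}$ times the sum of the three pairings of $\rho\otimes\rho$. Expanding the square,
$$\|\mathcal A-\mathcal A^0\|^2=\iint(w_x,w_y)^4-\frac6N\int(w_x,\rho w_x)^2+\frac{3(\operatorname{Tr}\rho^2)^2+6\operatorname{Tr}\rho^4}{N^2}.$$
By Cauchy–Schwarz, $\int(w_x,\rho w_x)^2\ge(\operatorname{Tr}\rho^2)^2/N$. By Proposition 10, $\operatorname{Tr}\rho^2=(\kappa/2+o(1))n$, and the first term is $(\frac34\kappa^2+o(1))\sigma^2$. Also $\operatorname{Tr}\rho^4\le\operatorname{Tr}\rho^2$. Hence $\|\mathcal A-\mathcal A^0\|=o(\sigma)$.

Apply the bounded operator $\mathsf R^{-1}\Pi$ in all four slots. Then $\mathcal A$ becomes the covariance of $\Pi\chi\,dW\,\chi\Pi$, and $\rho$ becomes $\Pi\chi^2\Pi=\mathrm{Id}+O(\vartheta)$.

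One of the three pairings is exactly the covariance due to the constant mode of $W$. That mode contributes $O(Ln/N)\,dt$ to the expected squared norm. The covariance of the remaining noise is therefore $(2/N)(\mathrm{Id}+\mathsf e)$, with $\|\mathsf e\|_{HS}=o(n)$.

By polar decomposition, this remaining noise equals $(\mathrm{Id}+\mathsf e)^{1/2}d\mathcal G$ for a Brownian motion $\mathcal G$ as in the statement. Finally, $\|(\mathrm{Id}+\mathsf e)^{1/2}-\mathrm{Id}\|_{HS}\le\|\mathsf e\|_{HS}$. ∎

Put $\tilde H=D|_{\mathcal H}+\mathcal G_{t_*}$. Resolvents on $\mathcal H$ are extended by zero to its complement.

**Proposition 12.** *There is $C_\epsilon$, independent of $L$, such that for large $L$, w.o.p.,*
$$\big\|\chi\big[(H_{t_*}-i\epsilon\sigma)^{-1}-(\tilde H-i\epsilon\sigma)^{-1}\big]\chi\big\|_{HS}^2\le\Big(\frac{C_\epsilon}L+o(1)\Big)\frac N\sigma. \tag{7.1}$$
*Also, for each fixed $w\in[\epsilon,1]$, w.o.p.,*
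$$\big|N^{-1}\operatorname{Tr}(\tilde H-iw\sigma)^{-1}-i\kappa\big|\le C_\epsilon/L+o(1). \tag{7.2}$$

*Proof.* In this proof, implicit constants may depend on $\epsilon$ but not on $L$. We have $\eta\asymp\sigma\asymp t_*-t_1$. The resolvent $\tilde G=(D|_{\mathcal H}+\mathcal G_t-i\eta)^{-1}$ satisfies
$$d\tilde G=-\tilde G\,d\mathcal G\,\tilde G+(N^{-1}\operatorname{Tr}\tilde G-i\kappa)\tilde G^2dt+N^{-1}\tilde G^3dt.$$

Put $\tilde\Psi=\sup_x|(p_x,\tilde Gp_x)-i\kappa|$. By (5.7), initially $\tilde\Psi\lesssim1/L+o(1)$. While $\tilde\Psi\le1$, we have
$$\|\tilde Gp_x\|^2\lesssim1/\sigma,\qquad|N^{-1}\operatorname{Tr}\tilde G-i\kappa|\le\tilde\Psi+o(1).$$
So $(p_x,\tilde Gp_x)$ has drift $O((\tilde\Psi+o(1))/\sigma)$ and total quadratic variation $O(1/n)$. Gronwall's inequality gives $\tilde\Psi\le C_\epsilon/L+o(1)$ w.o.p. The same argument with $\eta+(w-\epsilon)\sigma$ in place of $\eta$ proves (7.2).

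Let $\tilde\Gamma=\chi\tilde G\chi$ and $\Upsilon=\Gamma-\tilde\Gamma$. By the Ward identity, initially
$$\|\Upsilon\|_{HS}^2\le\int\|(1-\Pi)G\chi_x\|^2dx\lesssim(1/L+o(1))N/\sigma.$$
The drift of $\Upsilon$ has Hilbert–Schmidt norm $\lesssim(1/L+o(1))N^{1/2}\sigma^{-3/2}$. Its martingale part is
$$-\Upsilon\,dW\,\Gamma-\tilde\Gamma\,dW\,\Upsilon-\chi\tilde G(\Pi\chi\,dW\,\chi\Pi-d\mathcal G)\tilde G\chi+d\mathcal E.$$
The rows of $\Gamma$ and $\tilde\Gamma$ have squared norm $O(1/\sigma)$. So the first two terms have total quadratic variation rate $O(\|\Upsilon\|_{HS}^2/\sigma)$. By Lemma 11 and (5.3), the last two have rate $o(N/\sigma^2)$.

Thus $y=\sigma\|\Upsilon\|_{HS}^2/N$ satisfies
$$dy\le C_\epsilon\big(y+L^{-2}+o(1)\big)\,dt/\sigma+d\mathcal M$$
for a scalar martingale $\mathcal M$.

To bound $\mathcal M$, write the martingale part of $\Upsilon$ as $-\Gamma\,dW\,\Gamma+\chi\tilde G\,d\mathcal G\,\tilde G\chi+d\mathcal E$. Use $\|\Upsilon\|_{HS}^2\lesssim N/\sigma$, (2.6) and (5.3). The three terms contribute $O(1/n)$, $O(1/n^2)$ and $O(\vartheta)$ to the total quadratic variation of $\mathcal M$. Hence $\mathcal M=o(1)$ w.o.p., and Gronwall's inequality proves (7.1). ∎

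## 8. All quasimodes of the matrix model are random waves

Fix $h\in C(M)$, points $y_1,\dots,y_q\in\mathbb R^d$, and a bounded Lipschitz function $F$ on $\mathbb R^q$. With $x_l=\exp^{\mathfrak g}_x(\iota_xy_l)$, define
$$\mathcal T(f)=\frac1N\int h(x)\,F\big(\sqrt N\,\chi f(x_1),\dots,\sqrt N\,\chi f(x_q)\big)\,dx,$$
$$\mathcal T_{\mathfrak B}=\Big(\frac1N\int h\Big)\,\mathbb E\,F\big(\mathfrak B(y_1),\dots,\mathfrak B(y_q)\big).$$
By (F1), $\mathcal T$ is $O(1)$-Lipschitz on real $L^2$.

**Proposition 13.** *Given $\delta>0$ and $C_1$, take $\epsilon$ small and then $L$ large. W.o.p., every unit vector $f\in\mathcal H$ with $\|\tilde Hf\|\le C_1\epsilon\sigma$ satisfies $|\mathcal T(f)-\mathcal T_{\mathfrak B}|\lesssim\delta$.*

*Proof.* Here the constants do not depend on $\epsilon$ or $L$. Fix a small $w\le\delta^2$, and assume $\epsilon\le w^2$.

Take $L$ to be a multiple of $\epsilon$, and divide $[-L,L]$ into intervals of length $\epsilon$. This splits $\mathcal H$ into spectral blocks for $D$, of dimensions $n_i\asymp\epsilon n$. Replace $D$ by a scalar on each block, changing it by at most $\epsilon\sigma$. Call the resulting random matrix $H'$. Its law is invariant under conjugation by $\prod_iO(n_i)$.

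The eigenvalues have moved by at most $\epsilon\sigma$. So (7.2) gives, for each fixed $w'\in[\epsilon,1]$,
$$\operatorname{Im}\operatorname{Tr}(H'-iw'\sigma)^{-1}\asymp N. \tag{8.1}$$
Let $\mathcal H'$ be the spectral subspace of $H'$ for $[-\sqrt\epsilon\,\sigma,\sqrt\epsilon\,\sigma]$. Then $\dim\mathcal H'\lesssim\sqrt\epsilon\,n$. Every $f$ in the statement is within $O(\sqrt\epsilon)$ of a unit vector of $\mathcal H'$. It suffices to treat those unit vectors.

*Step 1: no vector of $\mathcal H'$ concentrates on a few blocks.* Let $\mathsf Q$ project onto a union of blocks of total length at most $w$, so that $\operatorname{rank}\mathsf Q\lesssim wn$. Put $\zeta=iC_0w\sigma$, where $C_0$ is a large constant and $C_0w\le1$.

Let $G_1$ be the resolvent at $\zeta$ of the compression of $H'$ to $\ker\mathsf Q$. Let $\mathsf B=\mathsf QH'(1-\mathsf Q)$. By (8.1) and interlacing, $\operatorname{Tr}\operatorname{Im}G_1\gtrsim N$ if $C_0$ is large. Also $\|\operatorname{Im}G_1\|\le(C_0w\sigma)^{-1}$.

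The matrix $\mathsf B$ is independent of $G_1$. Its entries are independent centred Gaussians of variance comparable to $\sigma/N$. For a fixed unit vector $v\in\operatorname{Ran}\mathsf Q$, the form $(v,\mathsf B\operatorname{Im}G_1\mathsf B^Tv)$ has mean $\gtrsim\sigma$. By Bernstein's inequality, it deviates from this mean by more than a quarter of the mean with probability at most $2e^{-cC_0wn}$. A net of size $e^{Cwn}$ therefore shows that $\mathsf B\operatorname{Im}G_1\mathsf B^T\gtrsim\sigma$ on $\operatorname{Ran}\mathsf Q$, w.o.p.

The Schur complement formula now gives $\|\mathsf Q(H'-\zeta)^{-1}\mathsf Q\|\lesssim1/\sigma$. The projection onto $\mathcal H'$ is at most $2C_0w\sigma\operatorname{Im}(H'-\zeta)^{-1}$. Hence
$$\|\mathsf Qf\|^2\lesssim w\qquad\text{for all unit }f\in\mathcal H'.$$
There are boundedly many choices of $\mathsf Q$, so this holds for all of them at once.

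A unit vector has at most $w/\epsilon$ block components with $\|f_i\|^2>\epsilon/w$. Remove these components. We conclude that each unit $f\in\mathcal H'$ is within $O(\sqrt w)$ of a vector $f^\circ$ with $\|f_i^\circ\|^2\le\epsilon/w$ for every $i$.

*Step 2: random rotation.* Fix $H'$ with the preceding properties. Let $O$ be Haar distributed in $\prod O(n_i)$. The components of $Of^\circ$ are independent and uniform on spheres.

The number of blocks is fixed, and $n_i\to\infty$. So, uniformly in $x$ and $f^\circ$, the vector $(\sqrt N\,\chi Of^\circ(x_l))_l$ is asymptotically Gaussian. By (5.7), its covariance is
$$\sum_i\|f_i^\circ\|^2\frac N{n_i}(\chi_{x_l},\Pi_i\chi_{x_{l'}})=\|f^\circ\|^2\,\mathbb E\,\mathfrak B(y_l)\mathfrak B(y_{l'})+o(1),$$
where $\Pi_i$ projects onto block $i$. Thus $\mathbb E\,\mathcal T(Of^\circ)=\mathcal T_{\mathfrak B}+O(\delta)$.

As a function on the product of unit spheres, $\mathcal T(Of^\circ)$ is $O(\sqrt{\epsilon/w})$-Lipschitz. It therefore deviates from its mean by more than $\delta$ with probability at most $2e^{-c\delta^2wn}$. This rate does not depend on $\epsilon$.

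A $\delta$-net of the unit sphere of $\mathcal H'$ has at most $(3/\delta)^{C\sqrt\epsilon\,n}$ points. For small $\epsilon$, a union bound proves the assertion for every unit vector of $O\mathcal H'$. Finally, $OH'O^T$ has the same law as $H'$. ∎

## 9. Proof of Theorem 1

We apply the estimates on deterministic grids of $\lambda$ with polynomially many points in each dyadic interval. The auxiliary couplings depend on $\lambda$, but the conclusions below concern only $\varphi$. So the Borel–Cantelli lemma applies.

**Part 3.** By (2.3) and the min–max principle, each $E_j$ is $1+O(\vartheta)$ times the corresponding eigenvalue of $H_{t_*}$. By (5.7), the number of $E_j\in[0,\sigma]$ is $(\kappa/\pi+o(1))N\sigma$. This is the asserted Weyl law in a frequency window of length about $\lambda\sigma/2$. Choose $1.2\gamma<\varepsilon$, and add consecutive windows.

**Part 2.** Choose a grid point with $|E_j|\le\sigma$, and take $z=i\sigma$. By (2.3), (2.5) and Proposition 9,
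$$|\chi v_j(x)|=|(G\chi_x,(H_{t_*}-z)v_j)|\lesssim\sigma^{1/2}.$$
Equation (2.3) also says that $(P-1)v_j$ is $v_j$ times a function of size $O(\vartheta)$. By (F1), $\|(1-\chi)v_j\|_p\lesssim\vartheta\|v_j\|_p$ for $p=2$ and $p=\infty$. Hence
$$\|u_j\|_\infty\lesssim\sqrt{N\sigma}\lesssim\lambda^{0.6\gamma},$$
and $\gamma$ is arbitrarily small.

**Part 1.** Fix a functional $\mathcal T$ and $\delta>0$. Consider the window $|E_j|\le\epsilon^2\sigma$. By (2.3),
$$-i\epsilon\sigma\,\chi(H_{t_*}-i\epsilon\sigma)^{-1}\chi v_j=v_j+O(\epsilon).$$
Put $f_j=-i\epsilon\sigma(\tilde H-i\epsilon\sigma)^{-1}\chi v_j$. Then $f_j\in\mathcal H$, $\|\tilde Hf_j\|\le\epsilon\sigma$ and $\chi f_j=f_j+O(\vartheta)$.

The $v_j$ are orthogonal for the weight $e^{2(\varphi-\varphi_0)}=1+O(\vartheta)$. By (7.1) and Bessel's inequality, $\|v_j-f_j\|\lesssim\epsilon$ for all but $(C_\epsilon/L+o(1))n$ indices in the window.

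Choose $\epsilon\le\delta$ as in Proposition 13. Then choose $L$ so large that the number of exceptional indices is at most $\delta\epsilon^2n$. W.o.p., all other indices in the window satisfy
$$|\mathcal T(v_j)-\mathcal T_{\mathfrak B}|\lesssim\delta. \tag{9.1}$$

Cover the frequency axis by such windows, with bounded overlap. The sum of $\epsilon^2n$ over the windows below frequency $\lambda$ is $O(\lambda^d)$. By Weyl's law, the indices for which (9.1) fails have upper density $O(\delta)$, almost surely on $\{\varphi\in\mathcal K\}$.

It remains to return to $u_j$. The function $u_j-\sqrt N\chi v_j$ has mean square $O(\vartheta)$. By interior elliptic estimates and (F1), the $C^3$ norms of both terms on balls $B(x,R)$, for fixed $R$, are bounded in mean square over $x$. Their difference therefore tends to zero in probability, uniformly on such balls. The exponential maps of $\mathfrak g$ and $\lambda_j^2g$ differ by $o(1)$ on bounded sets. Hence
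$$\mathcal T(v_j)=\frac1{\operatorname{Vol}(g)}\int h(x)\,F\big(u_{j,x}(y_1),\dots,u_{j,x}(y_q)\big)\,d\mathrm{vol}_g(x)+o(1).$$
The same elliptic estimates give tightness of $u_{j,x}$ in $C^2_{\rm loc}(\mathbb R^d)$.

Finally, take a countable convergence-determining family of functionals $\mathcal T$, and let $\delta\to0$ along a sequence. A diagonal argument produces the density-one set $\mathcal J$. None of the events used depends on the choice of eigenbasis. ∎
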